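\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RA}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Chain}{Chain}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}
\sloppy
\title{De Branges chains and Fekete subsets of the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all division-invariant subspaces in the space of Cauchy transforms of a discrete planar measure whose support has finite convergence exponent. Up to finite dimension, they correspond to subsets of the support which are in equilibrium for a weighted logarithmic energy. On the real line this describes the de Branges chain of a canonical system in terms of its spectral measure, which may be arbitrary. We also answer two questions of Abakumov, Baranov and Belov: we show that every division-invariant subspace is generated by one function, and we describe the attraction sets of all spaces with localization of zeros.
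\end{abstract}

\keywords{Cauchy transforms, de Branges spaces, nearly invariant subspaces, canonical systems, Fekete points, localization of zeros}
\subjclass{46E22, 30D15, 34B20, 47A15, 41A30}

\maketitle

\section{Introduction and main results}

A discrete measure in the plane generates a Hilbert space of Cauchy transforms in which zeros can be divided out. Much of the structure of this space is carried by the subspaces with the same property. For a measure on the real line, the symmetric subspaces of this kind form the de Branges chain, which encodes the Hamiltonian of a canonical system.

The de Branges theory shows that the measure determines the chain, but it does not say what the members of the chain look like. Abakumov, Baranov and Belov \cite[Section 1.4]{ABB1} count the recovery of the subspaces from the ambient space among the deepest questions of the theory. They studied the chains in which every subspace has an immediate predecessor.

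In this paper we give a list of all the subspaces in terms of the measure. Each subspace is governed by a subset of the support, and the subsets which occur are characterized by an equilibrium inequality. The proof does not use the de Branges theory and applies to measures in the plane, where the subspaces need not form a chain.

\subsection{The spaces of Cauchy transforms}
Let $T\subset\CC\setminus\{0\}$ be an infinite set and let $\mu=\sum_{t\in T}\mu_t\delta_t$, $\mu_t>0$. We assume throughout that, for some $k\in\NN$,
\begin{equation}\label{stand}
\sum_{t\in T}|t|^{-2k}<\infty,\qquad \sum_{t\in T}\mu_t|t|^{-2}<\infty .
\end{equation}
No separation of $T$ is required. Put
$$
\HH=\HH(T,\mu)=\biggl\{f(z)=\sum_{t\in T}\frac{a_t\mu_t^{1/2}}{z-t}:\ a\in\ell^2(T)\biggr\},\qquad \|f\|=\|a\|_{\ell^2}.
$$
Fix an entire function $A$ whose zeros are simple and form the set $T$. The space $A\HH$ is known as a Cauchy--de Branges space \cite{BMS,ABB2}. For $f\in\HH$ we write $\ZZ_f$ for the zero set of $Af$.

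A linear space $\KK\subset\HH$ has the {\it division property} if $f/(z-w)\in\KK$ whenever $f\in\KK$ and $w\in\ZZ_f$. If $\KK$ is also closed, we call it a {\it division subspace}. These are the nearly invariant subspaces without common zeros of \cite{ABB2}. They also appear as invariant subspaces of rank one perturbations of compact normal operators \cite{Bar1}. Put
$$
D^j\KK=\{g:\ g,zg,\dots,z^jg\in\KK\},\qquad \KK^{(j)}=\overline{D^j\KK}.
$$

\subsection{Balanced functions and Fekete functions}
Let
$$
\Omega=\CC\setminus\bigcup_{t\in T}D(t,|t|^{-2k}).
$$
An estimate ``on $\Omega$'' always refers to $z\to\infty$, $z\in\Omega$. A meromorphic function is {\it tempered} if it is $O(|z|^n)$ on $\Omega$ for some $n$.

\begin{definition}
Let $B$ be an entire function with simple zeros, such that its zero set $Z$ lies in $T$ and $Y=T\setminus Z$ is infinite. We call $B$ balanced if, for some $M\in\NN$, we have $1/B=O(|z|^M)$ on $\Omega$ and
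\begin{equation}\label{bal}
\mu_t^{1/2}|B(t)|\lesssim |st|^M\,|s-t|\,\mu_s^{1/2}|B'(s)|,\qquad s\in Z,\ t\in Y.
\end{equation}
A balanced function is called a Fekete function if
\begin{equation}\label{fek}
\mu_t^{1/2}|B(t)|\le |s-t|\,\mu_s^{1/2}|B'(s)|,\qquad s\in Z,\ t\in Y.
\end{equation}
\end{definition}

For a finite set $Z$, inequality \eqref{fek} says that the weighted Vandermonde product $\prod_{s}\mu_s^{1/2}\prod_{\{s,s'\}}|s-s'|$ cannot be increased by moving one point of $Z$ to a vacant point of $T$. The inequality retains its meaning for infinite $Z$, although the product does not.

Given a balanced function $B$ and an integer $n\ge M+4k+1$, put
$$
\KK_n(B)=\{f\in\HH:\ fB=O(|z|^n)\ \text{on }\Omega\}.
$$
The spaces $\KK_n(B)^{(j)}$, $j\ge0$, are said to be {\it associated with} $B$. We say that $\KK_1$ is {\it almost contained} in $\KK_2$ if $\KK_1\cap\KK_2$ has finite codimension in $\KK_1$. The following theorem is our main result.

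\begin{theorem}\label{main}
Let $T$ and $\mu$ satisfy \eqref{stand}.
\begin{enumerate}
\item[(i)] Every space associated with a balanced function is an infinite-dimensional division subspace of $\HH$.
\item[(ii)] Every infinite-dimensional division subspace $\KK$ is associated with a balanced function. If $\KK$ has infinite codimension, then $\KK=\KK_n(B)^{(j)}$, where $B$ is a Fekete function and $n,j$ are bounded by a constant depending only on $k$.
\item[(iii)] Let $\KK_1$ and $\KK_2$ be associated with $B_1$ and $B_2$. Then $\KK_1$ is almost contained in $\KK_2$ if and only if $B_2/B_1$ is tempered.
\end{enumerate}
\end{theorem}

Thus, modulo finite dimension, the ordered set of infinite-dimensional division subspaces is the set of balanced functions ordered by growth. The finite-dimensional subspaces are elementary (see Subsection \ref{prel}), and those of finite codimension were found in \cite{Bar2}.

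Theorem \ref{main} continues a line of results that begins with de Branges' solution of the Bernstein problem \cite{dB1}; see also \cite{SY}, and Borichev and Sodin \cite{BS1} for weighted $\ell^p$ spaces. These results say that if the annihilator of the polynomials is nonzero, then it contains the residues of some function $1/B$. They concern one particular subspace and decide whether it is trivial. Here the subspace is arbitrary, and $B$ is chosen so that it determines the subspace. Entire functions of nearly maximal growth were used to construct examples of nearly invariant subspaces in \cite{ABBH}. Ordering theorems for division subspaces, together with an example where the ordering fails, are given in \cite{ABB2}.

It was asked in \cite[Section 1.3]{ABB2} whether each division subspace is generated by a single function. The answer is positive, with no finite-dimensional error.

\begin{theorem}\label{gen}
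For every nonzero division subspace $\KK$ there is an entire function $G$ with simple zeros such that $A\KK$ is the closed linear span of the functions $G/(z-\lambda)$, $G(\lambda)=0$.
\end{theorem}

\subsection{De Branges spaces}
Now let $T\subset\RR$ and let $A$ be real on $\RR$. Then $A\HH$ is a de Branges space \cite{dB2}. Its de Branges subspaces (without common zeros, as in \cite{ABB1}) are the spaces $A\KK$, where $\KK\neq\{0\}$ is a division subspace invariant under $f\mapsto f^*$, $f^*(z)=\overline{f(\bar z)}$. The other division subspaces differ from these by exponential factors \cite{Mal}. In this setting everything can be expressed through subsets of $T$.

\begin{definition}
A set $Z\subset T$ is balanced \textup(respectively, Fekete\textup) if $T\setminus Z$ is infinite and
$$
B_Z(z)=\lim_{R\to\infty}\prod_{s\in Z,\ |s|<R}\Bigl(1-\frac zs\Bigr)
$$
is an entire function of Cartwright class satisfying \eqref{bal} \textup(respectively, \eqref{fek}\textup).
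\end{definition}

Put $U_Z(y)=\log|B_Z(iy)|=\frac12\sum_{s\in Z}\log(1+y^2/s^2)$, and let $K_\BB$ denote the reproducing kernel of a space $\BB$.

\begin{theorem}\label{real}
Let $T\subset\RR$. For each balanced set $Z$ the function $B_Z$ is balanced, and the following statements hold.
\begin{enumerate}
\item[(i)] The infinite-dimensional de Branges subspaces of $A\HH$ are exactly the spaces $A\KK$, where $\KK$ is associated with $B_Z$ for some balanced set $Z$. If $\KK$ has infinite codimension, $Z$ may be taken to be a Fekete set.
\item[(ii)] If $\KK$ is associated with $B_Z$, then
$$
\tfrac12\log K_{A\KK}(iy,iy)=\log|A(iy)|-U_Z(y)+O(\log y),\qquad y\to+\infty.
$$
\item[(iii)] Let $\KK_1,\KK_2$ correspond to the sets $Z_1,Z_2$. Then $\KK_1$ is almost contained in $\KK_2$ if and only if $U_{Z_2}(y)\le U_{Z_1}(y)+O(\log y)$.
\end{enumerate}
\end{theorem}

\begin{example}
Let $T=\mathbb Z+\frac12$ and $\mu_t=1$, so that $A\HH$ is the Paley--Wiener space $PW_\pi$ for $A(z)=\cos\pi z$. Then $2\mathbb Z+\frac12$ is a Fekete set, and it corresponds to $PW_{\pi/2}$.
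\end{example}

\subsection{Canonical systems}
The spectrum of a canonical system with an integrable Hamiltonian satisfies \eqref{stand} with $k=1$, so Theorem \ref{real} covers all such systems. It recovers the growth of every truncated system up to a polynomial factor. Two truncations have the same function $U_Z$ modulo $O(\log y)$ if and only if the interval between them consists of finitely many indivisible intervals.

We can also treat systems on the half-line, whose spectral measures need not be discrete. Let $\sigma$ be a positive measure on $\RR$ with unbounded support and $\int(1+x^2)^{-1}d\sigma<\infty$. A de Branges space is {\it regular} if it is closed under the maps $F\mapsto(F(z)-F(w))/(z-w)$. Denote by $\Chain(\sigma)$ the family of regular de Branges spaces isometrically embedded in $L^2(\sigma)$. This is the chain of the canonical system with spectral measure $\sigma$ \cite{dB2,Rom}. A space is called {\it terminal} if it contains a nonzero function which vanishes $\sigma$-a.e.\ outside a bounded set. Terminal spaces can exist only if $\sigma$ is discrete near infinity.

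For $m\in\mathbb Z$ put $I_m=[m,m+1)$. If $\sigma|_{I_m}$ is carried by at most $m^2+1$ points, we keep it. Otherwise we replace it by its Gauss quadrature with $m^2+1$ nodes. Let $\mu$ be the resulting measure and $T$ its support. Moving the origin, we may assume that $0\notin T$; then \eqref{stand} holds with $k=2$. For $\KK\subset\HH(T,\mu)$ put
$$
\KK^\perp=\Bigl\{F\in L^2(\mu):\ \sum_{t\in T}F(t)\Res_tf=0\ \text{ for all } f\in\KK\Bigr\}.
$$

\begin{theorem}\label{half}
Let $A\KK$ be a de Branges subspace of $A\HH(T,\mu)$ of infinite dimension and infinite codimension. Then the elements of $\KK^\perp$ extend to entire functions, which form an infinite-dimensional non-terminal space $\BB\in\Chain(\sigma)$. Every infinite-dimensional non-terminal space in $\Chain(\sigma)$ arises in this way.

If $\KK$ is associated with $B_Z$, then $B_Z/Q\in\BB$ for every polynomial $Q$ of sufficiently high degree with simple zeros in $Z$, and
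$$
\tfrac12\log K_\BB(iy,iy)=U_Z(y)+O(\log y),\qquad y\to+\infty.
$$
\end{theorem}

The supremum of the exponential types in $\Chain(\sigma)$ was found by Poltoratski \cite{Pol}. Its stability under exponentially small perturbations of $\sigma$ is due to Borichev and Sodin \cite{BS2}, and our discretization is in the spirit of their result. Belov and Borichev \cite{BB} studied indivisible intervals and subspaces of equal type, mainly for the spectrum $\mathbb Z$ and for smooth weights. Theorems \ref{real} and \ref{half} deal with all the members of the chain, without regularity assumptions. They do not give a closed formula for the Hamiltonian.

\subsection{Attraction sets}
Let $T\subset\RR$ be {\it power separated}: for some $N$, $|t-t'|\gtrsim|t|^{-N}$ for all distinct $t,t'\in T$. Take $k$ so large that all but finitely many of the closed discs $\overline{D(t,|t|^{-2k})}$ are disjoint.

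Following \cite{ABB1}, we say that $\HH$ has the {\it localization property} if $\ZZ_f\setminus\bigcup_tD(t,1)$ is finite for every nonzero $f\in\HH$. The {\it attraction set} $T_f$ then consists of those $t$ for which $D(t,|t|^{-2k})$ meets $\ZZ_f$. It is considered up to finite sets. The spaces with finitely many attraction sets were characterized in \cite{ABB1}; see \cite{ABB3} for the planar theory. The analytic description of the attraction sets in the remaining case is the problem posed at the end of \cite{ABB1}. The next theorem solves it.

\begin{theorem}\label{loc}
Let $T\subset\RR$ be power separated. The space $\HH$ has the localization property if and only if, for every balanced set $Z$ and every $J>0$,
\begin{equation}\label{slack}
\mu_t^{1/2}|B_Z(t)|\lesssim|t|^{-J},\qquad t\in T\setminus Z.
\end{equation}
In this case the infinite attraction sets are, up to finite sets, exactly the complements of the balanced sets.
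\end{theorem}

The criterion can be computed in concrete cases. Given a linear order $\prec$ on $\NN$, put
\begin{equation}\label{weights}
T=\{2^n\}_{n\in\NN},\qquad \mu_{2^n}=4^{-\psi(n)},\qquad \psi(n)=\sum_{m<n,\ m\prec n}(n-m).
\end{equation}

\begin{theorem}\label{ord}
The space defined by \eqref{weights} has the localization property if and only if $\prec$ is a well-ordering. Its infinite attraction sets are then, up to finite sets, the infinite final segments of $(\NN,\prec)$. Consequently:
\begin{enumerate}
\item[(i)] every nonzero countable ordinal is the order type, under reverse inclusion, of the family of infinite attraction sets of some space;
\item[(ii)] the set of weights $(\mu_t)\in(0,1]^T$ for which $\HH(T,\mu)$ has the localization property is not a Borel set.
\end{enumerate}
\end{theorem}

By (ii), the quantifier over subsets of $T$ in Theorem \ref{loc} cannot be replaced by countably many conditions on series and limits.

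\smallskip
\textbf{Notations.} We write $U\lesssim V$ for $U\le CV$ with $C$ independent of the variables, and $U\asymp V$ for a two-sided estimate. The open disc with centre $z$ and radius $r$ is $D(z,r)$. If $g$ has at most simple poles, all of them in $T$, we call $a_t(g)=\mu_t^{-1/2}\Res_tg$ the {\it coefficients} of $g$ and put $\|g\|_1=\sum_t|a_t(g)|$. For an entire function $Q$, the symbol $\ZZ_Q$ means its usual zero set.

\section{Subspaces associated with a balanced function}

In this section we prove statements (i) and (iii) of Theorem \ref{main}.

\subsection{Preliminaries}\label{prel}
The radii of the excluded discs have a finite sum. Hence we can fix circles $\Gamma_j=\{|z|=R_j\}\subset\Omega$ with $R_j\ge2^j$. Considering the cases $|t|\ge2|z|$ and $|t|<2|z|$, we get
\begin{equation}\label{basic}
\frac{|t|}{|z-t|}\lesssim|z|^{2k+1},\qquad z\in\Omega,\ |z|\ge1,\ t\in T.
\end{equation}

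\begin{lemma}\label{ML}
Let $g$ be meromorphic with at most simple poles, all in $T$, and with residues $\rho_t$. Assume that $\Sigma=\sum_t|\rho_t||t|^{-p-1}<\infty$ for an integer $p\ge0$, and put
$$
S(z)=\sum_{t\in T}\frac{\rho_t\,(z/t)^p}{z-t}.
$$
\begin{enumerate}
\item[(i)] We have $|S(z)|\lesssim\Sigma\,|z|^{p+2k+1}$ on $\Omega$, and $S'$ is tempered.
\item[(ii)] If $g=O(|z|^n)$ on the circles $\Gamma_j$, then $g-S$ is a polynomial of degree at most $\max(n,p+2k+1)$. In particular, $g$ is tempered.
\item[(iii)] If $p=0$ and $g\to0$ on $\Omega$, then $g=S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) follows from \eqref{basic}, and (ii) from the Cauchy estimates for the entire function $g-S$. For (iii), apply the residue theorem to $\int_{\Gamma_j}g(\zeta)(\zeta-z)^{-1}d\zeta$, which tends to zero.
\end{proof}

By (iii), a function with coefficients in $\ell^2$ which tends to zero on $\Omega$ belongs to $\HH$. By (i), every $f\in\HH$ is $O(|z|^{2k+1})$ on $\Omega$.

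If $f\in\HH$ and $w\in\ZZ_f$, then $f/(z-w)\in\HH$. Its coefficients are $a_t(f)/(t-w)$ for $t\ne w$, and $\mu_w^{-1/2}f(w)$ at $w$ if $w\in T$. So division by $z-w$ is bounded on $\{f:w\in\ZZ_f\}$. We will use three standard facts.

\smallskip
(D1) {\it If $\KK$ has the division property, $f\in\KK$, $R$ is a rational function bounded at infinity and $RAf$ is entire, then $Rf\in\KK$.} This follows from the partial fraction expansion of $R$.

\smallskip
(D2) {\it A nonzero linear space with the division property has no common zeros, and its closure is a division subspace.} The first claim follows by repeated division. For the second, choose $h$ in the space with $(Ah)(w)=1$. If $f_i\to f$ and $w\in\ZZ_f$, divide the functions $f_i-(Af_i)(w)h$ by $z-w$.

\smallskip
(D3) {\it A $\nu$-dimensional space of entire functions in which zeros can be divided out has the form $\{pG:\deg p<\nu\}$, where $G$ has no zeros.} Indeed, a nonzero element with $m$ zeros produces $m+1$ independent elements, so $m\le\nu-1$. Some nonzero element has $\nu-1$ zeros, and it generates the whole space by division.

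\subsection{The domain of multiplication}
For $\KK=\HH$, a more precise form of the next lemma is contained in \cite{Bar2}.

\begin{lemma}\label{dom}
Let $\KK$ be an infinite-dimensional division subspace and let $e\in\NN$.
\begin{enumerate}
\item[(i)] $\KK^{(e)}$ is an infinite-dimensional division subspace of codimension at most $e$ in $\KK$.
\item[(ii)] Every division subspace between $\KK^{(e)}$ and $\KK$ is equal to $\KK^{(j)}$ for some $j\le e$.
\item[(iii)] $\KK$ is the linear span of the functions $z^ig$, where $0\le i\le e$ and $g\in D^e\KK$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1.} We show that $\dim\KK/\KK^{(1)}\le1$. Take linearly independent $f_1,f_2\in\KK$ and put $b_t=|a_t(f_1)|^2+|a_t(f_2)|^2$. We claim that
$$
\Phi(w)=\sum_tb_t\frac{|t|^2}{|w-t|^2}
$$
tends to zero along some sequence $w_i\in\Omega$, $w_i\to\infty$.

Let $R=2^j$ and $E_j=\Omega\cap\{R\le|w|\le2R\}$. The area of $E_j$ is at least $R^2$ for large $j$. By dominated convergence, the terms with $|t|\le R/2$ or $|t|\ge4R$ contribute $o(1)$ to $\Phi$, uniformly on $E_j$. For the other terms we have $(4R)^{-2k}\le|w-t|\le6R$. Hence their total contribution has mean value $O(j\beta_j)$ over $E_j$, where $\beta_j=\sum_{R/2<|t|<4R}b_t$. Since $\sum_j\beta_j<\infty$, we have $\liminf j\beta_j=0$, and the claim follows.

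Choose $h_i=\alpha_if_1+\gamma_if_2$ with $|\alpha_i|^2+|\gamma_i|^2=1$ and $h_i(w_i)=0$. The function $w_ih_i/(w_i-z)$ lies in $D^1\KK$, and its distance to $h_i$ is at most $\Phi(w_i)^{1/2}$. Passing to a subsequence, we find a nontrivial combination of $f_1$ and $f_2$ in $\KK^{(1)}$.

{\it Step 2.} By (D1), $D^e\KK$ contains $f/P$ whenever $f\in\KK$, $\deg P=e$ and $Af/P$ is entire. So $D^e\KK$ is infinite-dimensional. It has the division property, and by (D2) the space $\KK^{(e)}$ is a division subspace.

Fix $g_0\in D^e\KK$ with $g_0(0)=1$ and consider the bounded operator $Lf=(f-f(0)g_0)/z$. For $0\le j\le e$ it maps $D^j\KK$ into $D^{j+1}\KK$. It maps onto this space, because $L(zh)=h$. Thus $L^j\KK=D^j\KK$ for $j\le e+1$. Iterating the identity $f=f(0)g_0+zLf$, we obtain (iii).

By Step 1, $\KK=\CC f_*+\KK^{(1)}$ for some $f_*$. Therefore $\KK^{(j)}=\CC L^jf_*+\KK^{(j+1)}$ for $j\le e$, and (i) follows. On $X=\KK/\KK^{(e)}$ the operator $L$ is nilpotent, $L^jX=\KK^{(j)}/\KK^{(e)}$, and $\dim X/LX\le1$. So $L$ acts on $X$ as a single Jordan block, and its only invariant subspaces are $L^jX$. A division subspace containing $g_0$ is invariant under $L$. This proves (ii).
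\end{proof}

\subsection{An approximation result}
Let $B$ be balanced, with $M$, $Z$ and $Y$ as in the definition. Fixing one of the points in \eqref{bal}, we get
\begin{equation}\label{one}
\mu_t^{1/2}|B(t)|\lesssim|t|^{M+1},\quad t\in Y,\qquad\qquad \mu_s^{1/2}|B'(s)|\gtrsim|s|^{-M-1},\quad s\in Z.
\end{equation}
If $Z=\emptyset$, then $B$ is constant and \eqref{one} follows from \eqref{stand}. For $q\ge M+2k+1$ put
$$
\RA_q(B)=\{r/B:\ r\text{ is rational, has at most simple poles, all in }Y,\ \ r=O(|z|^{-q})\}.
$$
By \eqref{one} and Lemma \ref{ML}, this is an infinite-dimensional linear subspace of $\HH$, and its elements have coefficients in $\ell^1$. Suppose that a division subspace contains $1/(BQ)$, where $Q$ is a polynomial of degree at most $q$ with simple zeros in $Y$. Then, by (D1), it contains $\RA_q(B)$.

\begin{proposition}\label{sand}
Let $n\ge M+4k+1$, $q\ge M+2k+1$ and $e=n+q+M+2k+1$. Then $\KK_n(B)$ is a division subspace containing $\RA_q(B)$, and $D^e\KK_n(B)$ lies in the closure of $\RA_q(B)$ in the norm $\|\cdot\|_1$.
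\end{proposition}

\begin{proof}
For $f\in\HH$, the residues of $fB$ are $O(\|f\||t|^{M+1})$. Let $S_f$ be the series of Lemma \ref{ML} for $fB$, with $p=M+2k$. Then $f\in\KK_n(B)$ if and only if $fB-S_f$ is a polynomial of degree at most $n$. The values of $fB-S_f$ outside $T$ depend continuously on $f$, so $\KK_n(B)$ is closed. The division property and the inclusion $\RA_q(B)\subset\KK_n(B)$ are clear.

Let $g\in D^e\KK_n(B)$. Then $a_t(g)=O(|t|^{-e})$ and $gB=O(|z|^{n-e})$ on $\Omega$. Fix a polynomial $Q$ of degree $q$ with simple zeros in $Y$. The function $QBg$ tends to zero on $\Omega$. Its poles lie in $Y\setminus\ZZ_Q$, and its residues are
$$
c_t=Q(t)B(t)\mu_t^{1/2}a_t(g)=O(|t|^{-2k}).
$$
By Lemma \ref{ML}(iii),
$$
g=\sum_{t\in Y\setminus\ZZ_Q}g_t,\qquad g_t(z)=\frac{c_t}{B(z)Q(z)(z-t)}\in\RA_q(B).
$$
The coefficient of $g_t$ at $t$ is $a_t(g)$, and its coefficients at the zeros of $Q$ are $O(|c_t|)$. For $s\in Z$, inequality \eqref{bal} gives
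$$
|a_s(g_t)|=\frac{|Q(t)a_t(g)|}{|Q(s)|}\cdot\frac{\mu_t^{1/2}|B(t)|}{|s-t|\,\mu_s^{1/2}|B'(s)|}\lesssim|t|^{q+M-e}|s|^{M-q}.
$$
Hence $\|g_t\|_1\lesssim|t|^{-2k}$, and the series converges in the norm $\|\cdot\|_1$.
\end{proof}

\begin{corollary}\label{crit}
A division subspace $\KK$ is associated with $B$ if and only if
\begin{equation}\label{between}
\RA_q(B)\subset\KK\subset\KK_n(B)
\end{equation}
for some $q$ and $n$. If \eqref{between} holds, then $\KK=\KK_n(B)^{(j)}$ with $j\le n+q+M+2k+1$.
\end{corollary}

\begin{proof}
We have $\RA_{q+j}(B)\subset D^j\KK_n(B)$, so the associated spaces satisfy \eqref{between}. Conversely, \eqref{between} and Proposition \ref{sand} give $\KK_n(B)^{(e)}\subset\KK$, and Lemma \ref{dom}(ii) applies.
\end{proof}

\subsection{Proof of statements (i) and (iii) of Theorem \ref{main}}
Statement (i) follows from Proposition \ref{sand} and Lemma \ref{dom}.

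If $B_2/B_1$ is tempered, then $\KK_1\subset\KK_n(B_2)$ for large $n$. By Corollary \ref{crit} and Lemma \ref{dom}, $\KK_2$ has finite codimension in $\KK_n(B_2)$. So $\KK_1$ is almost contained in $\KK_2$. Conversely, if this is so, then some nonzero element $r/B_1$ of $\RA_q(B_1)$ belongs to $\KK_2$. Hence $rB_2/B_1$ is tempered, and so is $B_2/B_1$. \qed

\section{Construction of a Fekete function}

This section contains the proof of statement (ii) of Theorem \ref{main}. Let $\KK$ be an infinite-dimensional division subspace.

Suppose first that $\KK$ contains a nonzero rational function. By (D1) it contains $\RA_q(1)$ for large $q$. Since $\HH=\KK_n(1)$, Corollary \ref{crit} shows that $\KK$ is associated with $B=1$ and has finite codimension. So from now on we assume that {\it $\KK$ contains no nonzero rational function}.

Put $\KK^1=\{f\in\KK:\|f\|_1<\infty\}$. Let $V_1\subset V_2\subset\dots$ be finite-dimensional subspaces of $\KK^1$, and let $\VV$ be the closure of their union in the norm $\|\cdot\|_1$. Assume that
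\begin{equation}\label{large}
D^d\KK\subset\VV
\end{equation}
for some $d\in\NN$. We construct a balanced function from these data, and in Subsection \ref{twice} we apply the construction twice.

\subsection{The choice of nodes}
We begin with the classical determinant argument behind Fekete points and Auerbach bases. Let $g_1,\dots,g_l$ be a basis of $V_N$. Choose a set $Y_N=\{t_1,\dots,t_l\}\subset T$ which maximizes $|\det(a_{t_j}(g_i))|$. The maximum is positive, and it is attained because the coefficients tend to zero. By Cramer's rule, $V_N$ has a basis $\{f_{N,t}\}_{t\in Y_N}$ such that
$$
a_\tau(f_{N,t})=\delta_{\tau t},\quad\tau\in Y_N,\qquad\qquad|a_\tau(f_{N,t})|\le1,\quad\tau\in T.
$$
Thus,
\begin{equation}\label{lagr}
f=\sum_{t\in Y_N}a_t(f)f_{N,t},\qquad f\in V_N.
\end{equation}
Passing to a subsequence, we may assume that the indicator functions of $Y_N$ converge pointwise to the indicator function of a set $Y$. By \eqref{lagr} and dominated convergence,
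\begin{equation}\label{uniq}
|a_\tau(f)|\le\sum_{t\in Y}|a_t(f)|,\qquad\tau\in T,
\end{equation}
for $f\in\bigcup_NV_N$, and hence for all $f\in\VV$. Since $\VV$ is infinite-dimensional, $Y$ is infinite. Put $Z=T\setminus Y$.

\subsection{Passage to the limit}
Write
\begin{equation}\label{split}
f_{N,t}(z)=P_{N,t}(z)+\sum_{\tau\in T}a_\tau(f_{N,t})\,\mu_\tau^{1/2}\,\frac{(z/\tau)^k}{z-\tau},\qquad\deg P_{N,t}<k.
\end{equation}
By \eqref{stand}, $\sum_\tau\mu_\tau^{1/2}|\tau|^{-k-1}<\infty$. So, on each compact set, the tails of the series in \eqref{split} have a summable majorant independent of $N$ and $t$.

\begin{lemma}\label{bdd}
The polynomials $P_{N,t}$, $N\in\NN$, $t\in Y_N$, form a bounded set.
\end{lemma}

\begin{proof}
Otherwise there are $N_i\to\infty$, $t_i\in Y_{N_i}$ and $\lambda_i\to\infty$ such that $P_{N_i,t_i}/\lambda_i$ converges to a polynomial $P\ne0$. We may assume that the sequence $t_i$ is constant or tends to infinity. Take a polynomial $Q$ of degree $k$ with simple zeros in $Y$, different from $t_i$ for large $i$. For large $i$ these zeros belong to $Y_{N_i}\setminus\{t_i\}$, whence
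$$
h_i=\frac{f_{N_i,t_i}}{\lambda_iQ}\in\KK.
$$
The coefficients of $h_i$ at $\tau\notin\ZZ_Q$ are $O(|\tau|^{-k})$, uniformly in $i$. At $u\in\ZZ_Q$ the coefficient equals $f_{N_i,t_i}(u)/(\lambda_i\mu_u^{1/2}Q'(u))$, which is bounded by \eqref{split}. So $h_i$ is bounded in $\HH$, and it converges to $P/Q$ outside $T$. Since $\KK$ is weakly closed, $P/Q\in\KK$. This contradicts our assumption on $\KK$.
\end{proof}

By a diagonal process we may assume that, for each $t\in Y$, the polynomials $P_{N,t}$ and all the coefficients of $f_{N,t}$ converge. Then $Af_{N,t}\to Af_t$ locally uniformly, where $f_t$ is meromorphic and
\begin{equation}\label{coef}
a_\tau(f_t)=\delta_{\tau t},\quad\tau\in Y,\qquad\qquad|a_s(f_t)|\le1,\quad s\in Z.
\end{equation}
The function $f_t$ need not belong to $\HH$. However, the weak compactness argument of Lemma \ref{bdd}, with $\lambda_i=1$, shows that
\begin{equation}\label{ftQ}
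f_t/Q\in\KK\quad\text{if $\deg Q=k$ and $Q$ has simple zeros in $Y\setminus\{t\}$.}
\end{equation}
For a fixed $z\notin T$, the values $f_{N,t}(z)$ are bounded uniformly in $N$ and $t$. Hence we may pass to the limit in \eqref{lagr} and then use continuity in the norm $\|\cdot\|_1$. We get
\begin{equation}\label{interp}
f(z)=\sum_{t\in Y}a_t(f)f_t(z),\qquad f\in\VV,\ z\notin T.
\end{equation}

\subsection{The function $B$}
Let $\mathcal N$ be the set of meromorphic functions $h$ with at most simple poles, all in $Z$, such that $h/Q\in\KK$ for some polynomial $Q$ of degree $k+1$ with simple zeros in $Y$. By (D1) this then holds for every such $Q$, so $\mathcal N$ is a linear space. By \eqref{coef} and \eqref{ftQ}, it contains the nonzero functions $(z-t)f_t$, $t\in Y$.

The dimension $\nu$ of $\mathcal N$ is at most $k+1+d$. Indeed, fix $Q$ of degree $k+1+d$ with simple zeros in $Y$. For $h\in\mathcal N$ we have $h/Q\in D^d\KK\subset\VV$, and the coefficients of $h/Q$ vanish on $Y\setminus\ZZ_Q$. By \eqref{uniq}, $h$ is determined by its values on $\ZZ_Q$.

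Let $A_Z$ be an entire function whose zeros are simple and form the set $Z$. If $h\in\mathcal N$ and the entire function $A_Zh$ vanishes at $w$, then $Ah/Q$ vanishes at $w$ for every $Q$ as in the definition of $\mathcal N$. Hence $h/(z-w)\in\mathcal N$. Applying (D3) to $A_Z\mathcal N$, we get
$$
\mathcal N=\{p/B:\ \deg p<\nu\},
$$
where $B$ is entire and its zeros are simple and form the set $Z$. In particular,
\begin{equation}\label{BQ}
\frac1{BQ}\in\KK\quad\text{if $\deg Q=k+1$ and $Q$ has simple zeros in $Y$.}
\end{equation}
Therefore $1/B=O(|z|^{3k+2})$ on $\Omega$. The set $Z$ is infinite, since otherwise $1/(BQ)$ would be rational by Lemma \ref{ML}(ii).

We can now write
$$
f_t(z)=\frac{p_t(z)}{B(z)(z-t)},\qquad\deg p_t<\nu,
$$
and \eqref{coef} becomes
\begin{equation}\label{pt}
p_t(t)=\mu_t^{1/2}B(t),\qquad|p_t(s)|\le|s-t|\,\mu_s^{1/2}|B'(s)|,\qquad t\in Y,\ s\in Z.
\end{equation}
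Fixing one point $t$ in \eqref{pt}, we get $\mu_s^{1/2}|B'(s)|\gtrsim|s|^{-1}$ on $Z$. Fixing $\nu$ points $s$, we see that the coefficients of the polynomial $p_t$ are $O(|t|)$. Hence
$$
|p_t(t)-p_t(s)|\lesssim|s-t|\,|t|\,|st|^{\nu}\lesssim|st|^{\nu+1}|s-t|\,\mu_s^{1/2}|B'(s)|.
$$
Together with \eqref{pt}, this shows that $B$ is balanced with $M=\max(\nu+1,3k+2)$.

For $g\in D^d\KK$, formulas \eqref{interp} and \eqref{basic} give
$$
g(z)B(z)=\sum_{t\in Y}a_t(g)\frac{p_t(z)}{z-t}=O(|z|^{\nu+2k})\quad\text{on }\Omega.
$$
By Lemma \ref{dom}(iii), $fB=O(|z|^{\nu+2k+d})$ on $\Omega$ for all $f\in\KK$. In view of \eqref{BQ}, the inclusions \eqref{between} hold, with $M$, $n$ and $q$ bounded in terms of $k$ and $d$.

\subsection{End of the proof of Theorem \ref{main}}\label{twice}
By the Cauchy--Schwarz inequality, $D^k\KK\subset\KK^1$. The space $\KK^1$ is separable in the norm $\|\cdot\|_1$. So we may first run the construction with $\VV=\KK^1$ and $d=k$. It gives a balanced function $B_0$ with
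$$
\RA_q(B_0)\subset\KK\subset\KK_n(B_0),
$$
where $n$, $q$ and the exponent $M$ of $B_0$ are bounded in terms of $k$.

Let $y_1,y_2,\dots$ be the points of $T\setminus\ZZ_{B_0}$ and put $Q_N=\prod_{i\le N}(z-y_i)$. We run the construction again with
$$
V_N=\Bigl\{\frac p{B_0Q_N}:\ \deg p\le N-q\Bigr\},\qquad N\ge q.
$$
The union of these spaces is $\RA_q(B_0)$. By Proposition \ref{sand}, condition \eqref{large} holds with $d$ bounded in terms of $k$. Let $B$ be the resulting balanced function.

This time $Y_N$ consists of $N-q+1$ zeros of $B_0Q_N$, and
$$
f_{N,t}=\frac{c_{N,t}}{B_0Q_N}\prod_{u\in Y_N\setminus\{t\}}(z-u)
$$
with a constant $c_{N,t}\neq0$. Thus the zeros of $Af_{N,t}$ are simple and form the set $(Y_N\setminus\{t\})\cup\{y_i:i>N\}$. By the Hurwitz theorem, the zeros of $Af_t$ are simple and form the set $Y\setminus\{t\}$. The function $A/(B\cdot(z-t))$ has the same zeros. Hence $p_t$ has no zeros, and so it is constant. Now \eqref{pt} is exactly \eqref{fek}, that is, $B$ is a Fekete function. It remains to apply Corollary \ref{crit}. \qed

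\section{Generators of division subspaces}

In this section we prove Theorem \ref{gen}. The finite-dimensional case follows from (D3), so let $\dim\KK=\infty$.

For $f\in\KK$, let $[f]$ be the closure of the set of all functions $Rf$, where $R$ is rational and bounded at infinity and $RAf$ is entire. By (D1) and (D2), $[f]$ is a division subspace contained in $\KK$. Suppose that $Af$ has simple zeros, and put $G=(z-\lambda_0)Af$ with $\lambda_0\notin\ZZ_f$. Then $A[f]$ is the closed span of the functions $G/(z-\lambda)$, $G(\lambda)=0$. So it suffices to find $f$ such that $Af$ has simple zeros and $[f]=\KK$.

\smallskip
{\it Step 1.} Let $B$ satisfy \eqref{between}. Take $Q$ of degree $q+1$ with simple zeros in $Y$, so that $1/(BQ)\in\KK^{(1)}$. Choose $f_0\in\KK\setminus\KK^{(1)}$ if this set is nonempty, and put $f_0=0$ otherwise. Consider
$$
f=f_0+\frac c{BQ}=\frac{g+c}{BQ},\qquad g=f_0BQ,\quad c\in\CC.
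$$
The zeros of $Af$ are simple for all but countably many $c$. Indeed, we need only exclude the critical values of $-g$ and at most one value of $c$ for each zero of $A/(BQ)$.

By \eqref{one} and Lemma \ref{ML}, $g'$ is tempered. So for some $J\ge1$ the curve $g(\Gamma_j)$ has length $O(R_j^{J-1})$, and its $R_j^{-J}$-neighbourhood has area $O(R_j^{-1})$. By the Borel--Cantelli lemma we can fix $c$ such that the zeros of $Af$ are simple and $|g+c|\ge R_j^{-J}$ on $\Gamma_j$ for large $j$. Then $1/(fB)$ is polynomially bounded on the circles $\Gamma_j$.

\smallskip
{\it Step 2.} The space $[f]$ is infinite-dimensional. Otherwise $Af$ has finitely many zeros, and $1/(fB)=(A/B)/(Af)$ has finitely many poles. This function is then rational, although it has infinitely many zeros.

By Theorem \ref{main}, $[f]$ is associated with a balanced function $B_1$. The function $B_1/B=(fB_1)/(fB)$ is polynomially bounded on the circles $\Gamma_j$. Its residues $B_1(s)/B'(s)$ are polynomially bounded, by \eqref{one} for $B_1$ and for $B$. So it is tempered, by Lemma \ref{ML}(ii). Hence $\KK\subset\KK_{n_1}(B_1)$ for large $n_1$, and Proposition \ref{sand} gives $\KK^{(e)}\subset[f]$ for some $e$. By Lemma \ref{dom}, $[f]=\KK^{(j)}$ for some $j$.

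If $\KK^{(1)}\ne\KK$, then $f\notin\KK^{(1)}$, and so $j=0$. If $\KK^{(1)}=\KK$, then the operator $L$ from the proof of Lemma \ref{dom} has dense range in $\KK$, and so $\KK^{(j)}=\KK$. \qed

\section{Structure of de Branges chains}

Here $T\subset\RR$. We use two classical results \cite[Lectures 16, 17]{Lev}. By Krein's theorem, an entire function is of Cartwright class if and only if it is of bounded type in both half-planes, and its exponential type is then determined by its growth on $i\RR$. Also, a real Cartwright class function which does not vanish at $0$ is a constant multiple of the principal value product over its zeros.

\subsection{Proof of Theorem \ref{real}}
Let $g$ have at most simple poles, all in $T$, and polynomially bounded residues. We claim that {\it $g$ is tempered if and only if it is of bounded type in both half-planes and is polynomially bounded on $i\RR$ near infinity}.

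The series $S$ of Lemma \ref{ML} is of bounded type in both half-planes, since it is $z^p$ times a linear combination of Herglotz functions. This gives the necessity. For the sufficiency, $g-S$ is of zero exponential type by Krein's theorem and is polynomially bounded on $i\RR$. So it is a polynomial by the Phragm\'en--Lindel\"of principle.

Let $B$ be real on $\RR$, have simple zeros in $T$ and satisfy \eqref{bal}. The residues of $1/B$ are then polynomially bounded. If $B$ is of Cartwright class, then $|B(iy)|\ge|B(0)|$. So the claim shows that $1/B$ is tempered if and only if $B$ is of Cartwright class. Thus the real balanced functions are the constant multiples of the functions $B_Z$ with $Z$ balanced. The spaces associated with them are $*$-invariant.

Conversely, let a $*$-invariant subspace $\KK$ be associated with $B$. Then it is also associated with $B^*$. By Theorem \ref{main}(iii), the zero-free entire function $B^*/B$ is tempered, and so it is constant. Hence $B$ is a constant multiple of a real function. This proves (i).

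The upper estimate in (ii) follows from the uniform boundedness principle for the functionals $f\mapsto y^{-n}B(iy)f(iy)$ on $\KK\subset\KK_n(B)$. The lower estimate follows from $1/(BQ)\in\KK$. Finally, $B_{Z_2}/B_{Z_1}$ has polynomially bounded residues by \eqref{one}. So (iii) follows from the claim and Theorem \ref{main}(iii). \qed

\subsection{Discretization of the spectral measure}
Let $\sigma$ and $\mu$ be as in Theorem \ref{half}. A regular de Branges space $\BB$ is generated by a function of exponential type (see, e.g., \cite{Rom}). Hence, for some $a>0$,
\begin{equation}\label{exp}
|F(z)|\lesssim\|F\|_\BB\,e^{a|z|},\qquad F\in\BB.
\end{equation}
The notion of a terminal space is the same for $\sigma$ and for $\mu$. This is clear if only finitely many of the measures $\sigma|_{I_m}$ were changed. Otherwise there are no terminal spaces for either measure, because a nonzero function of exponential type cannot have $m^2$ zeros in $[m,m+1]$ for infinitely many $m$.

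\begin{lemma}\label{disc}
The non-terminal spaces in $\Chain(\sigma)$ and in $\Chain(\mu)$ coincide as sets of functions, and their norms are equivalent.
\end{lemma}

\begin{proof}
Let $\BB$ be a non-terminal space in the chain of one of the two measures, and denote the other measure by $\eta$. Let $F\in\BB$, $\|F\|_\BB=1$, and let $p$ be the Taylor polynomial of $F$ at $m$ of degree $m^2$. By \eqref{exp}, $|F-p|\lesssim e^{a|m|}2^{-m^2}$ on $I_m$. The Gauss quadrature is exact for $|p|^2$, and $\mu(I_m)=\sigma(I_m)\lesssim1+m^2$. Hence
\begin{equation}\label{close}
\bigl|\,\|F\|_{L^2(I_m,\sigma)}-\|F\|_{L^2(I_m,\mu)}\bigr|\le\varepsilon_m,\qquad\sum_m\varepsilon_m^2<\infty,
\end{equation}
with $\varepsilon_m$ independent of $F$. In particular, $\|F\|_{L^2(\eta)}\lesssim\|F\|_\BB$.

Suppose that $\|F_i\|_\BB=1$ and $\|F_i\|_{L^2(\eta)}\to0$. Every weak limit point of $F_i$ vanishes $\eta$-a.e., and so is zero, since $\BB$ is not terminal. Hence $F_i\to0$ locally uniformly. Now \eqref{close} gives $1\le\sum_{|m|>m_0}\varepsilon_m^2$ for every $m_0$, which is impossible. Thus the two norms are equivalent on $\BB$. With the norm of $L^2(\eta)$, the space $\BB$ satisfies the axioms of \cite[Theorem 23]{dB2} and is still regular.
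\end{proof}

\subsection{Proof of Theorem \ref{half}}
By Lemma \ref{disc} we may work with $\Chain(\mu)$. Steps 1 and 2 are a standard duality argument from the theory of weighted approximation. The pairing $\langle F,f\rangle=\sum_tF(t)\Res_tf$ identifies $\HH$ with the dual of $L^2(\mu)$. Put
$$
C_{F,f}(z)=\sum_{t\in T}\frac{F(t)\Res_tf}{z-t}.
$$

{\it Step 1.} Let $\KK\ne\{0\}$ be a $*$-invariant division subspace and let $F\in\KK^\perp$. For $f,g\in\KK$ and $w\notin T$, the function $(g(w)f-f(w)g)/(z-w)$ lies in $\KK$. Pairing it with $F$, we get $g(w)C_{F,f}(w)=f(w)C_{F,g}(w)$. So $C_{F,f}/f$ does not depend on $f\in\KK\setminus\{0\}$. By (D2), it is an entire function which agrees with $F$ on $T$, and its values depend continuously on $F$. We denote it by $F$ again, so that
\begin{equation}\label{ext}
Ff=C_{F,f},\qquad f\in\KK.
\end{equation}
Let $w\notin T$ and $F_w=(F-F(w))/(z-w)$. By \eqref{ext}, $\langle F_w,f\rangle=F(w)f(w)-C_{F,f}(w)=0$. The partial fraction expansion of $1/((t-w)(z-t))$ gives $C_{F_w,f}=F_wf$. By continuity in $w$, the same is true for $w\in T$. Thus $\KK^\perp$ is $*$-invariant and is closed under difference quotients. If it is nonzero, it belongs to $\Chain(\mu)$.

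\smallskip
{\it Step 2.} Conversely, let $\BB\in\Chain(\mu)$ and let $\KK\subset\HH$ be its annihilator, so that $\BB=\KK^\perp$. For $F\in\BB$ and $f\in\KK$, the equalities $\langle F_w,f\rangle=0$ give \eqref{ext}. If $w\in\ZZ_f$, then
$$
\langle F,f/(z-w)\rangle=F(w)f(w)-C_{F,f}(w)=0,
$$
both for $w\notin T$ and for $w\in T$. So $\KK$ is a $*$-invariant division subspace.

If $\dim\KK<\infty$, then $\BB$ contains a nonzero element with finite support in $T$. If $\BB$ contains such an element $F$, then by \eqref{ext} the space $F\KK$ is finite-dimensional. Hence $\BB$ is non-terminal if and only if $\dim\KK=\infty$. Also, $\dim\BB$ is the codimension of $\KK$. This proves the first part of the theorem.

\smallskip
{\it Step 3.} Let $\KK$ satisfy \eqref{between} with $B=B_Z$. Since $\KK$ has infinite codimension, $Z$ is infinite. Taking $f=1/(BQ_1)\in\KK$ in \eqref{ext}, with $\deg Q_1=q$, we get $|F(iy)|\lesssim\|F\|\,y^q|B(iy)|$ for $F\in\BB$ and $y\ge1$.

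Now let $Q$ have simple zeros in $Z$ and $\deg Q\ge n+2$. Then $B/Q\in L^2(\mu)$ by \eqref{one}. For $f\in\KK$ we have $fB/Q=O(|z|^{-2})$ on $\Omega$. Integrating over $\Gamma_j$, we get $\langle B/Q,f\rangle=0$, and Lemma \ref{ML}(iii) gives $fB/Q=C_{B/Q,f}$. So $B/Q\in\BB$, which yields the lower estimate for $K_\BB(iy,iy)$. \qed

\section{Description of attraction sets}

In this section we prove Theorems \ref{loc} and \ref{ord}. We write $B=B_Z$ and $Y=T\setminus Z$.

\subsection{Sufficiency of condition \eqref{slack}}
Let $f\in\HH\setminus\{0\}$, and let $\KK$ be the smallest $*$-invariant division subspace containing $f$. If $\dim\KK<\infty$, then $\ZZ_f$ is finite by (D3). Otherwise, by Theorem \ref{real}, $\KK$ satisfies \eqref{between} for some balanced set $Z$.

For $h\in\KK_n(B)$, condition \eqref{slack} and Lemma \ref{ML} give
$$
hB=P_h+\sum_{t\in Y}\frac{\rho_t}{z-t},\qquad\deg P_h\le n,\qquad\sum_{t\in Y}|\rho_t||t|^J\lesssim\|h\|\quad\text{for each }J.
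$$
For every $J\in\NN$,
$$
\sum_t\frac{\rho_t}{z-t}=\sum_{i<J}\frac{\sum_t\rho_tt^i}{z^{i+1}}+\frac1{z^J}\sum_t\frac{\rho_tt^J}{z-t}.
$$
The last sum is $O(1/|z|)$ on $\Omega$, as one sees by treating $|t|\le|z|/2$ and $|t|>|z|/2$ separately. So $hB$ has an asymptotic expansion $\sum_{i\le n}c_i(h)z^i$ on $\Omega$, and the functionals $c_i$ are continuous.

The set of those $h$ for which all $c_i(h)$ vanish is a $*$-invariant division subspace. It does not contain $\RA_q(B)$. By the minimality of $\KK$, it does not contain $f$. Therefore $fB=cz^i(1+o(1))$ on $\Omega$ for some $i\in\mathbb Z$ and $c\ne0$.

It follows that $f$ has finitely many zeros in $\Omega$. By the argument principle, $fB$ has as many zeros as poles in each distant disc $D(t,|t|^{-2k})$. Since $Af=fB\cdot(A/B)$, such a disc contains one point of $\ZZ_f$ if $t\in Y$, and none if $t\in Z$. Thus $\HH$ has the localization property, and $T_f=Y$.

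Conversely, if $Z$ is balanced and $Q$ is a polynomial of high degree with simple zeros in $Y$, then $1/(BQ)$ belongs to $\HH$ and has the zero set $Y\setminus\ZZ_Q$. So $Y$ is an attraction set.

\subsection{Necessity of condition \eqref{slack}}
We use a lacunary product, as in \cite[Section 3]{ABB1}. Suppose that \eqref{slack} fails for a balanced set $Z$. Then there are $J$ and points $u_j\in Y$ such that
$$
\mu_{u_j}^{1/2}|B(u_j)|\ge|u_j|^{-J},\qquad|u_{j+1}|\ge2|u_j|,
$$
and $Y\setminus\{u_j\}$ is infinite. The function
$$
R(z)=\prod_j\Bigl(1-\frac{2i}{z-u_j}\Bigr)
$$
has bounded residues and satisfies $|R(z)|\lesssim1+1/\dist(z,\{u_j\})$. Let $Q$ be a polynomial of high degree with simple zeros in $Y\setminus\{u_j\}$, and put $f=R/(BQ)$. Then $f\to0$ on $\Omega$. Its coefficients are in $\ell^2$, by \eqref{one}, the power separation and the choice of $u_j$. So $f\in\HH$. Since $f$ vanishes at all the points $u_j+2i$, the localization property fails. Theorem \ref{loc} is proved. \qed

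\subsection{Proof of Theorem \ref{ord}}
We identify $T$ with $\NN$. For $Z\subset\NN$ put $\varphi_Z(n)=\sum_{m\in Z,\,m<n}(n-m)$. Then
$$
|B_Z(2^n)|\asymp2^{\varphi_Z(n)},\quad n\notin Z,\qquad\qquad|B_Z'(2^n)|\asymp2^{\varphi_Z(n)-n},\quad n\in Z.
$$
So a set $Z$ with infinite complement is balanced if and only if, for some $C$,
\begin{equation}\label{comb}
\psi(n)-\varphi_Z(n)\ge-Cn,\quad n\notin Z,\qquad\qquad\psi(n)-\varphi_Z(n)\le Cn,\quad n\in Z.
\end{equation}
Condition \eqref{slack} means that $(\psi(n)-\varphi_Z(n))/n\to+\infty$ along the complement of $Z$. Neither condition is affected by finite changes of $Z$. Every initial segment of $(\NN,\prec)$ satisfies \eqref{comb} with $C=0$.

Suppose that $\prec$ is not a well-ordering. Then there is a nonempty final segment $Y$ without a least element, and $Z=\NN\setminus Y$ is balanced. There are infinitely many $n\in Y$ such that $n\prec m$ for all $m\in Y$ with $m<n$. For these $n$ we have $\psi(n)=\varphi_Z(n)$. So \eqref{slack} fails.

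Now let $\prec$ be a well-ordering and let $Z$ be balanced. After removing finitely many points, we may assume that $Z$ is empty or has no $\prec$-largest element. Let $I$ be the initial segment generated by $Z$. We show that $I\setminus Z$ is finite; we may assume that $Z\neq\emptyset$.

Call $n\in Z$ a record if $m\prec n$ for all $m\in Z$ with $m<n$. The records increase in both orders and are $\prec$-cofinal in $Z$. If $I\setminus Z$ contains $J$ points, then for all large records $n$,
$$
\psi(n)-\varphi_Z(n)=\sum_{m<n,\ m\prec n,\ m\notin Z}(n-m)\ge Jn-O(1).
$$
By \eqref{comb}, $J\le C$. So $Z$ differs from $I$ by a finite set.

For each $J$, the $J$ least elements of $\NN\setminus I$ precede all its other elements. Hence $\psi(n)-\varphi_I(n)\ge Jn-O(1)$ for $n\notin I$, and \eqref{slack} holds. By Theorem \ref{loc}, the space has the localization property, and its infinite attraction sets are the infinite final segments.

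If $\prec$ has type $\omega\cdot\beta$, then the final segments, taken up to finite sets, start at the ordinals $\omega\cdot\gamma$, $\gamma<\beta$. This proves (i). The weights \eqref{weights} depend continuously on the order $\prec$, regarded as a point of $2^{\NN\times\NN}$. By the Lusin--Sierpi\'nski theorem \cite[Theorem 27.12]{Kec}, the well-orderings do not form a Borel set. This proves (ii). \qed

\medskip
A balanced set does not distinguish subspaces which are separated by finitely many indivisible intervals. It would be interesting to find a direct rule for the number of distinct subspaces associated with a given set. For regular spaces with spectrum $\mathbb Z$, this number is at most two by \cite{BB}.

\end{document}
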